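# THE EXACT HAUSDORFF MEASURE OF BROWNIAN CUT POINTS

Claude

*Autonomous unpublished manuscript*

Consider a Brownian path in $\mathbb R^d$, $d\in\{2,3\}$, and let $\delta$ be the dimension of its set of cut points. We prove that this set almost surely has positive and finite Hausdorff measure in the gauge $r^\delta(\log\log(1/r))^{1-\delta/d}$. We also determine the exact gauge of the set of cut times.

**Introduction.** For the classical random sets attached to Brownian motion, such as the range [4, 11] and the zero set [12], one can name a gauge function in which the Hausdorff measure is positive and finite. Much less is known about the sets whose dimension is governed by an intersection exponent. The basic example is the set of cut points.

Let $W$ be a standard Brownian motion in $\mathbb R^d$. The set of *cut times* of $W[0,1]$ is

$$(0.1)\qquad \mathcal C=\{t\in(0,1): W[0,t)\cap W(t,1]=\varnothing\},$$

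and $W(\mathcal C)$ is the set of *cut points*. The interesting dimensions are $d=2$ and $d=3$, to which we restrict ourselves. Burdzy [2] proved that cut points exist. Lawler [7] showed that $W(\mathcal C)$ and $\mathcal C$ have Hausdorff dimensions $\delta$ and $\delta/2$, where

$$\delta=2-\xi.$$

Here $\xi$ is the intersection exponent: two independent Brownian motions started at distance $1$ reach distance $R$ without meeting with probability of order $R^{-\xi}$. In the plane $\xi=5/4$ [8]. In space its value is unknown, and lies in $[1/2,1]$ (see [3]).

The finest description so far is due to Holden, Lawler, Li and Sun [6], who constructed the $\delta$-dimensional Minkowski content of the cut points. Minkowski content only involves covers by balls of equal size, and it does not determine the Hausdorff gauge. To our knowledge, no exact gauge was known in either dimension. We prove the following.

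THEOREM. *Let $d\in\{2,3\}$. With probability one, the set of cut points has positive and finite Hausdorff measure in the gauge*

$$r\mapsto r^{\delta}\Big(\log\log\frac1r\Big)^{1-\delta/d},$$

*and the set of cut times has positive and finite Hausdorff measure in the gauge*

$$s\mapsto s^{\delta/2}\Big(\log\log\frac1s\Big)^{1-\delta/2}.$$

*Both measures have finite expectation.*

In the plane the two gauges are $r^{3/4}(\log\log(1/r))^{5/8}$ and $s^{3/8}(\log\log(1/s))^{5/8}$. In space the two powers of the iterated logarithm are different. In both dimensions, the $\delta$-dimensional Hausdorff measure of the cut points is zero.

The closest earlier result is the recent solution by OpenAI [10] of Schramm's problem on the exact gauge of SLE curves, completed by Zhan [13, 14]. That gauge has the same form, with $d=2$, and the form goes back to the random recursive constructions of Graf, Mauldin and Williams [5]. We use no theorem from these papers. As in [10], we produce exceptionally dense regions by forcing the path along a serpentine. Our covering argument is of the type used by Taylor and Wendel [12].

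The exponent $1-\delta/d$ has a simple explanation. Divide the unit cube into $m^d$ cells. With probability $e^{-O(m^d)}$, the path runs through all of them along a self-avoiding tube, and collects a mass of cut points of order $m^{d-\delta}$. Among $\log(1/r)$ scales, one can therefore expect to see $m^d$ of order $\log\log(1/r)$. The difficulty is to show that there is no cheaper way to collect this mass. Hitting estimates alone cannot do it: in space, the path can visit every cell with probability much larger than $e^{-m^3}$.

Our argument resembles the one by which Beffara [1] obtained the two-point estimate for SLE in the absence of independence. The trajectory is cut into *tasks*, following the order in which it returns near the marked points, and the strong Markov property is applied to each task. The geometry of the past makes returns so costly that one can sum over all orders. In [1] there are two marked points and the sum is computed by hand. It is observed there that a superharmonic function for the chain of tasks would also do the job, but none was found. Here there are about $m^d$ marked points, and we may lose only a constant factor for each. We construct a superharmonic function, as a product over the marked points of a potential measuring how much room the past has left. Conformal invariance plays no role, apart from the planar Beurling estimate and the value of $\xi$.

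Section 1 recalls the non-intersection estimates that we need. Section 2 contains the first and second moment estimates, and Section 3 the exponential moment estimate, which is the core of the proof. Finiteness is proved in Section 4 and positivity in Section 5. The last section comments on the resulting measure.

**1. Preliminaries.** Constants $c,C\in(0,\infty)$ depend only on $d$ unless otherwise stated. We write $B(z,r)$ for open balls, $B(r)=B(0,r)$, and $|E|$ for Lebesgue measure. When convenient, $W$ is extended to all real times. About $\xi$ we only use that $0<\xi\le5/4$, that is, $3/4\le\delta<2$.

The two statements of the theorem are proved together. Set

- in the *spatial case*: $D(t,u)=|W_t-W_u|$ and $k=d$;
- in the *temporal case*: $D(t,u)=|t-u|^{1/2}$ and $k=2$.

Let $V_r(t)=\{u\in[0,1]:D(t,u)<r\}$ and

$$h(r)=r^\delta\big(\log\log(e^e+1/r)\big)^{1-\delta/k}.$$

This function is increasing, and $h(ar)\le a^\delta h(r)$ for $a\geq1$. Let $\mathcal H$ be the Hausdorff measure on $[0,1]$ associated with $h$ and the pseudo-metric $D$. We have to show, in both cases, that $E\,\mathcal H(\mathcal C)<\infty$ and that $\mathcal H(\mathcal C)>0$ almost surely.

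A time $t\in I=[a,b]$ is *$\varepsilon$-cut for $I$* if $W[a,t-\varepsilon^2]\cap W[t+\varepsilon^2,b]=\varnothing$, where either range may be empty. Define a measure on $I$ by

$$\nu^I_\varepsilon(dt)=\varepsilon^{-\xi}\,\mathbf 1\{t\text{ is $\varepsilon$-cut for }I\}\,dt,$$

and let $M_\varepsilon(I)$ be its total mass. When $I$ is omitted, it is $[0,1]$. Three properties will be used repeatedly.

- If $J\subset I$, then $\nu_\varepsilon^I\le\nu_\varepsilon^J$ on $J$. In particular, $I\mapsto M_\varepsilon(I)$ is subadditive.
- $M_\varepsilon([0,s])$ has the law of $s^{\delta/2}M_{\varepsilon/\sqrt s}$.
- If $t_n\to t\in(0,1)$, $\varepsilon_n\to0$ and $t_n$ is $\varepsilon_n$-cut, then $t\in\mathcal C$.

For small $u>0$ and $L=\log(1/u)$, let $\mathcal R(u)$ be the event that every interval $J\subset[0,1]$ of length at least $u^4$ satisfies

$$|J|^{1/2}/L\le\operatorname{diam}W(J)\le|J|^{1/2}L.$$

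A union bound over dyadic intervals gives

$$(1.1)\qquad P(\mathcal R(u)^c)\le Ce^{-cL^2}.$$

We also recall a consequence of the Cameron–Martin formula. If $f$ is $K$-Lipschitz on $[0,T]$ and $W_0=f(0)$, then

$$(1.2)\qquad P\big(|W-f|\le\kappa\text{ on }[0,T]\big)\ge c\exp(-K^2T/2-CT/\kappa^2).$$

Now let $X$ and $Y$ be independent Brownian motions started in a closed ball $\bar B(r_*)$. For $r\ge r_*$, let $T_r$ and $S_r$ be their exit times from $B(r)$, and let $\mathcal G_r$ be generated by the two paths up to these times. Set

$$N(r,R)=\{X[T_r,T_R]\cap Y[S_r,S_R]=\varnothing\},\qquad A_r=N(r_*,r).$$

Given $s_0>0$, let $\mathrm{Sep}_r$ be the event that $A_r$ holds, that $X(T_r)$ is at distance at least $s_0r$ from $Y[S_{r_*},S_r]$, and that $Y(S_r)$ is at distance at least $s_0r$ from $X[T_{r_*},T_r]$. The following estimates are proved in [7], Section 3; see also [9]. The third one is the separation lemma.

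PROPOSITION 1 (Lawler). *There is $s_0\in(0,1/2]$ such that the following hold, uniformly in $r_*\le r\le R$ and in the starting points:*

1. *If $X$ and $Y$ start at $0$, then $P(X[\varepsilon^2,1]\cap Y[\varepsilon^2,1]=\varnothing)\le C\varepsilon^\xi$;*
2. $P(N(r,R)\mid\mathcal G_r)\le C(r/R)^\xi$;
3. $P(\mathrm{Sep}_{er}\mid\mathcal G_r)\ge c\,P(A_{er}\mid\mathcal G_r)$;
4. *On $\mathrm{Sep}_r$, $P(A_R\mid\mathcal G_r)\ge c(r/R)^\xi$.*

We need two consequences.

LEMMA 2. *There is a constant $K_0$ such that, for $\rho\ge er$, on $\mathrm{Sep}_r$,*

$$P\big(\mathrm{Sep}_\rho,\ T_\rho-T_r\le K_0\rho^2,\ S_\rho-S_r\le K_0\rho^2\bigm|\mathcal G_r\big)\ge c(r/\rho)^\xi.$$

PROOF. Items 3 and 4 give $P(\mathrm{Sep}_\rho\mid\mathcal G_r)\ge c(r/\rho)^\xi$. Let $r_j=e^jr\wedge\rho$. By item 2 and the strong Markov property,

$$E[T_\rho-T_r;A_\rho\mid\mathcal G_r]\le C\sum_{j:\,r_j<\rho}(r/r_j)^\xi r_{j+1}^2\le C\rho^2(r/\rho)^\xi,$$

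because $\xi<2$. The same holds for $Y$, and Markov's inequality concludes. $\square$

For $r_*\le\rho\le r\le R$, let $\mathrm{Ret}(\rho,r)$ be the event that, after time $T_r$, $X$ visits $\bar B(\rho)$ before it hits $Y[S_{r_*},S_R]$.

LEMMA 3. *We have $P(N(r,R)\cap\mathrm{Ret}(\rho,r)\mid\mathcal G_r)\le C(\rho/r)^{1/2}(r/R)^\xi$. In particular,*

$$P(A_R\cap\mathrm{Ret}(\rho,r))\le C(\rho/r)^{1/2}(r_*/R)^\xi.$$

PROOF. Let $r_j=e^jr$, and let $n$ be the largest index with $r_n\le R$. Given $\mathcal G_{r_j}$, the probability that after $T_{r_j}$ the path $X$ reaches $\bar B(\rho)$ before hitting $Y[S_{r_*},S_{r_j}]$ is at most $C(\rho/r_j)^{1/2}$. This is Beurling's estimate if $d=2$, and follows from the hitting probability of a ball if $d=3$.

The return takes place in $[T_{r_j},T_{r_{j+1}})$ for some $j<n$, or after $T_{r_n}$. In the first case, apply the strong Markov property at the radii $r_j$ and $r_{j+1}$, and use item 2 for $N(r,r_j)$ and $N(r_{j+1},R)$. This bounds the probability by

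$$C(r/r_j)^\xi(\rho/r_j)^{1/2}(r_{j+1}/R)^\xi\le Ce^{-j/2}(\rho/r)^{1/2}(r/R)^\xi.$$

In the second case, the last factor on the left is not needed, since $r_n$ is comparable to $R$. Sum over $j$. $\square$

Finally, here is how we extend a separated configuration. On $\mathrm{Sep}_\rho$, let $x=X(T_\rho)$, $y=Y(S_\rho)$ and $v=(x-y)/|x-y|$. Since $|x|=|y|$, we have $x\cdot v=-y\cdot v\ge s_0\rho/2$. Set

$$H^+=\{z:z\cdot v>0\}\cap\big(\{|z|>\rho\}\cup B(x,s_0\rho)\big),$$

and define $H^-$ in the same way from $y$ and $-v$. As long as $X$ stays in $H^+$ and $Y$ in $H^-$, no intersection is created. A *guide* for $X$ is a path which goes straight from $x$ to $2x$ and then stays in $\{z\cdot v\ge s_0\rho/2,\ |z|\ge3\rho/2\}$. Every point within distance $s_0\rho/4$ of a guide lies in $H^+$. Guides for $Y$ are defined symmetrically.

**2. The first and second moment estimates.** Fix $\eta=1/20$. For a unit vector $v_0$, consider the tube event

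$$\mathcal T=\{|W_t-tv_0|\le\eta\text{ for all }t\in[0,1],\ |W_1-v_0|\le\eta/2\}.$$

PROPOSITION 4. *For all $\varepsilon>0$ and $t\in(0,1)$,*

$$P(t\text{ is $\varepsilon$-cut})\le C\varepsilon^\xi(t\wedge(1-t))^{-\xi/2}.$$

*Moreover, there is $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, $t\in[1/4,3/4]$ and any starting point $x_0$ with $|x_0|\le\eta/2$,*

$$P_{x_0}(\mathcal T,\ t\text{ is $\varepsilon$-cut})\ge c\varepsilon^\xi.$$

PROOF. The processes $X(s)=W_{t+s}-W_t$ and $Y(s)=W_{t-s}-W_t$ are independent Brownian motions. The upper bound is thus item 1 of Proposition 1, after scaling.

For the lower bound, let $w=v_0-x_0$, so that $1/2\le|w|\le2$. It suffices to obtain, with probability at least $c\varepsilon^\xi$,

$$(2.1)\qquad X[\varepsilon^2,1]\cap Y[\varepsilon^2,1]=\varnothing,\qquad |X(s)-sw|\vee|Y(s)+sw|\le\eta/4\quad\text{for }s\le1.$$

Indeed, $W_u$ is then within $\eta/2$ of $x_0+uw$ for all $u\in[0,1]$, which implies $\mathcal T$.

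Fix $\rho\le\eta/28$ with $(K_0+1)\rho\le1$. Let $\varepsilon\le\varepsilon_0:=\rho/e$ and $r_*=\varepsilon$. With probability at least $c$, we have $T_\varepsilon\vee S_\varepsilon\le\varepsilon^2$ and $\mathrm{Sep}_\varepsilon$ holds. By Lemma 2, the event

$$\{T_\varepsilon\vee S_\varepsilon\le\varepsilon^2\}\cap\mathrm{Sep}_\rho\cap\{T_\rho\vee S_\rho\le\rho\}$$

has probability at least $c\varepsilon^\xi$. It is invariant under rotations, so at the cost of a constant factor we may also require $v\cdot w\ge0.9|w|$.

The path which goes from $x$ to $2x$ in time $\rho$ and then moves with velocity $w$ is then a guide for $X$. Started at time $T_\rho$, it stays within $6\rho$ of $s\mapsto sw$. The same holds for $Y$ with $-w$. By (1.2), with conditional probability at least $c$, both motions follow their guides within distance $s_0\rho/4$ for a unit time. This implies (2.1). $\square$

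LEMMA 5. *We have $\sup_{\varepsilon>0}E[M_\varepsilon^2]<\infty$.*

PROOF. This is the two-point estimate of [7]; we include a proof for our cutoff. Let $X,Y$ start at $0$ and let $F(s)=\{X[\varepsilon^2,s]\cap Y[\varepsilon^2,s]=\varnothing\}$, so that $P(F(s))\le C(\varepsilon^2/s)^{\xi/2}$. The increment of $X$ over $[2^{-j-1}s,2^{-j}s]$ is independent of $F(2^{-j-1}s)$, which contains $F(s)$. Summing $L^2$ norms over $j\ge0$, and using $\xi<2$, we get

$$(2.2)\qquad E[|X(s)|^2;F(s)]\le Cs(\varepsilon^2/s)^{\xi/2}.$$

We also have, for $w\in\mathbb R^d$,

$$(2.3)\qquad P\big(X[0,1/8]\cap(w+Y[0,1/8])=\varnothing\big)\le C|w|^\xi.$$

To see this, assume $0<|w|\le1/10$ and discard the paths before time $|w|^2$. At that time, the density of their relative position is at most $C$ times that of $X(2|w|^2)-Y(2|w|^2)$. So (2.3) follows from the bound on $P(F(s))$.

Let $t<u$ be in $[1/4,3/4]$ and let $g=u-t$. We claim that

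$$(2.4)\qquad P(t\text{ and }u\text{ are $\varepsilon$-cut})\le C\varepsilon^{2\xi}g^{-\xi/2}.$$

If $g\le4\varepsilon^2$, this follows from Proposition 4. Otherwise, let $F_t$ be the event that $t$ is $\varepsilon$-cut for $[t-g/4,t+g/4]$, and define $F_u$ similarly. These two events are independent. Let $\Delta$ be the increment of $W$ over $J=[t-g/4,u+g/4]$. The parts of the path before and after $J$ must be disjoint. By (2.3), given the increments in $J$, this has probability at most $C|\Delta|^\xi\le Cg^{\xi/2}(1+|\Delta|^2/g)$. By (2.2),

$$E[1+|\Delta|^2/g;F_t\cap F_u]\le C(\varepsilon^2/g)^\xi,$$

and (2.4) follows.

Integrating (2.4) shows that $\nu_\varepsilon([1/4,3/4])$ is bounded in $L^2$. By scaling, the $L^2$ norm of $\nu_\varepsilon(2^{-j}[1/4,3/4])$ is at most $C2^{-j\delta/2}$. These intervals and their mirror images cover $(0,1)$. $\square$

The Paley–Zygmund inequality now gives our building block.

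COROLLARY 6. *For $\varepsilon\le\varepsilon_0$ and $|x_0|\le\eta/2$, we have $P_{x_0}(\mathcal T,\ \nu_\varepsilon([1/4,3/4])\ge c)\ge c$.*

**3. The exponential moment estimate.** We now bound the probability of finding too much mass in a small set, first in time and then in space.

3.1. *Preliminaries.* In time, subadditivity is enough. The recursion on moments below is in the spirit of [5].

LEMMA 7. *Uniformly in $\varepsilon>0$:*

1. *For $s>0$ and integers $m\ge1$, $P(M_\varepsilon([0,s])>Cs^{\delta/2}m^{2-\delta})\le e^{-m^2}$;*
2. *If $W$ starts in $\bar B(1)$ and $\tau$ is its exit time from $B(4)$, then $E\exp(cM_\varepsilon([0,\tau]))\le C$.*

PROOF. Fix $\varepsilon_1>0$ and let $a_n=\sup_{\varepsilon\ge\varepsilon_1}E[M_\varepsilon^n]/n!$, which is finite. Cutting $[0,1]$ in two gives

$$a_n\le2^{-n\delta/2}\sum_{i=0}^na_ia_{n-i}.$$

For $n\ge3$ we have $2\cdot2^{-n\delta/2}\le2^{-1/8}$, so that $a_n\le C\sum_{i=1}^{n-1}a_ia_{n-i}$. By Lemma 5, $a_1$ and $a_2$ are at most $C$. Comparison with the Catalan recursion yields $a_n\le C^n$, uniformly in $\varepsilon_1$. Hence $Ee^{cM_\varepsilon}\le C$. Item 1 follows by cutting $[0,s]$ into $m^2$ equal intervals and applying the exponential Markov inequality.

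Next, let $M^*=\sum_{j\ge0}\max_IM_\varepsilon(I)$, where the $j$th maximum is over the dyadic subintervals of $[0,1]$ of length $2^{-j}$. By subadditivity, $M_\varepsilon([0,s])\le M^*$ for all $s\le1$. For $n\ge3$,

$$\|M^*\|_n\le\sum_j2^{j/n-j\delta/2}\sup_{\varepsilon'}\|M_{\varepsilon'}\|_n\le Cn,$$

so $M^*$ also has a uniformly bounded exponential moment. Now $M_\varepsilon([0,\tau])$ is at most the sum of the first $\lceil\tau\rceil$ terms of a sequence of independent copies of $M^*$. By the Cauchy–Schwarz inequality,

$$Ee^{cM_\varepsilon([0,\tau])}\le\sum_{n\ge1}P(\tau>n-1)^{1/2}\big(Ee^{2cM^*}\big)^{n/2}.$$

Since $\tau$ has an exponential tail, this is bounded when $c$ is small. $\square$

Start a Brownian motion on the sphere of radius $4$. Its *stub* is the range of the path between its exit from $\{3<|z|<5\}$ and its exit from $\mathbb A=\{2<|z|<6\}$. Let $\varpi$ be the law of the stub when the starting point is uniform. By Harnack's inequality, there is $C_0$ such that, for every starting point on the sphere, the law of the stub lies between $C_0^{-1}\varpi$ and $C_0\varpi$. For a compact set $K$, let

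$$p(K)=\varpi\{\omega:\omega\cap K=\varnothing\}.$$

LEMMA 8. *There are a constant $U_0$ and a function $U$ on compact sets, with values in $[0,U_0]$, such that for every $K$ and every starting point on the sphere, the stub $\omega$ satisfies*

$$E\,U(K\cup\omega)\le U(K)-p(K).$$

PROOF. Let $\pi(\omega')=1-p(\omega')$ be the probability that an independent stub of law $\varpi$ hits $\omega'$, and set

$$U(K)=C_0\int\frac{\mathbf 1\{\omega'\cap K=\varnothing\}}{\pi(\omega')}\,\varpi(d\omega').$$

The stub $\omega$ avoids a given $\omega'$ with probability at most $1-\pi(\omega')/C_0$. The inequality follows by Fubini's theorem. It remains to check that $U_0=U(\varnothing)$ is finite.

Let $Z$ be the Brownian motion tracing $\omega'$, and let $\tau$ be the minimum of $1$ and the time it takes to move by $1/2$. Then $Z[0,\tau]$ lies in $\mathbb A_0=\{5/2\le|z|\le11/2\}$. The Green function of $\mathbb A$ is bounded below on $\mathbb A_0\times\mathbb A_0$, and bounded above by $C|z-z'|^{-(d-1)/2}$. The lower bound shows that $\pi(\omega')$ is at least $c$ times the capacity of $Z[0,\tau]$ in $\mathbb A$. Testing this capacity with the normalized occupation measure, we get

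$$\frac1{\pi(\omega')}\le\frac C{\tau^2}\int_0^1\!\!\int_0^1|Z_a-Z_b|^{-(d-1)/2}\,da\,db.$$

The variable $\tau^{-2}$ has moments of all orders. The $L^2$ norm of the double integral is at most $C\iint|a-b|^{-(d-1)/4}\,da\,db<\infty$. So $1/\pi$ is integrable. $\square$

3.2. *The spatial estimate.* Let $I=[a,b]$. Say that $t\in I$ is *$\rho$-regular for $I$* if $|W_u-W_t|<\rho$ for all $u\in I$ with $|u-t|\le\varepsilon^2$, and $\operatorname{diam}W[t,b]>12\rho$.

PROPOSITION 9. *There is a constant $C_1$ such that the following holds for all $I$, $\varepsilon$, $r$, $z$ and integers $m\ge1$. With probability at least $1-Ce^{-m^d}$,*

$$\nu_\varepsilon^I\{t:\ t\text{ is $(r/m)$-regular for }I,\ W_t-W_a\in B(z,r)\}\le C_1r^\delta m^{d-\delta}.$$

PROOF. By scaling and translation, assume $r=m$, $a=0$ and $W_0=0$. We must bound the mass by $C_1m^d$. Cover $B(z,m)$ by at most $Cm^d$ balls $\bar B(y,1)$ with $y\in\mathbb Z^d$. Split their centers into $13^d$ classes, in each of which the balls $\bar B(y,6)$ are disjoint. It is enough to treat one class $\mathcal P$.

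Define the *tasks* as follows, starting from $\gamma_0=0$.

- $\alpha_j$ is the first time $t\geq\gamma_{j-1}$ at which $W$ is in one of the balls $\bar B(y,1)$, $y\in\mathcal P$. Let $y_j$ be its center.
- $\beta_j$ is the next exit time from $B(y_j,4)$.
- $\gamma_j$ is the next exit time from $y_j+\mathbb A$.

If $\alpha_j=\infty$, the sequence stops. Let $\omega_j$ be the stub of the path $W-y_j$ started at time $\beta_j$; it ends at time $\gamma_j$. Let $K_y^j$ be the union of the $\omega_i$ with $i\le j$ and $y_i=y$. Say that task $j$ *succeeds* if $\omega_j\cap K_{y_j}^{j-1}=\varnothing$.

Suppose that $t$ is $\varepsilon$-cut and $1$-regular for $I$, and that $W_t\in\bar B(y,1)$ with $y\in\mathcal P$. Then $t\in[\alpha_j,\beta_j]$ for some $j$ with $y_j=y$. All stubs around $y$ are at distance at least $1$ from $W_t$. By regularity, the earlier ones are traced before time $t-\varepsilon^2$, the $j$th is traced after time $t+\varepsilon^2$, and $\gamma_j\le b$. So task $j$ succeeds, and $t$ is $\varepsilon$-cut for $[\alpha_j,\beta_j]$. The mass that we want to bound is therefore at most $\Sigma_\infty$, where

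$$\Sigma_n=\sum_{j\le n}M_\varepsilon([\alpha_j,\beta_j])\,\mathbf 1\{\text{task $j$ succeeds}\}.$$

By item 2 of Lemma 7 and convexity, we can fix $\theta>0$ such that $M=M_\varepsilon([\alpha_j,\beta_j])$ always satisfies

$$E[e^{\theta M}-1\mid\mathcal F_{\alpha_j}]\le\frac1{C_0(1+U_0)},$$

where $(\mathcal F_t)$ is the filtration of $W$. We claim that

$$(3.1)\qquad \Phi_n=e^{\theta\Sigma_n}\prod_{y\in\mathcal P}\big(1+U(K_y^n)\big)$$

is a supermartingale. Task $j$ changes only one factor of the product. Write $K=K_{y_j}^{j-1}$. Given $\mathcal F_{\beta_j}$, the task succeeds with probability at most $C_0p(K)$, while $M$ is already known. Using Lemma 8,

$$\begin{aligned}
&E\big[e^{\theta(\Sigma_j-\Sigma_{j-1})}(1+U(K\cup\omega_j))\bigm|\mathcal F_{\alpha_j}\big]\\
&\qquad\le1+U(K)-p(K)+(1+U_0)\,C_0\,p(K)\,E[e^{\theta M}-1\mid\mathcal F_{\alpha_j}]\\
&\qquad\le1+U(K).
\end{aligned}$$

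This proves the claim. It follows that

$$Ee^{\theta\Sigma_\infty}\le\Phi_0=(1+U_0)^{\#\mathcal P}\le e^{Cm^d},$$

and Markov's inequality ends the proof. $\square$

The computation is valid whichever center is visited next. This is how (3.1) replaces the sum over all orders of the tasks.

**4. Finiteness.** We show that, around almost all approximate cut times, some scale carries an exceptionally large mass.

4.1. *One scale.* We use the notation of Section 1. Let $\Lambda\ge10$, $K_1$ and $c_1$ be constants to be chosen. Consider an integer $m\geq 1$ and radii satisfying

$$r_*\le r/e,\qquad er\le\rho,\qquad\Lambda\rho\le R,\qquad\varepsilon m\le\varepsilon_0\rho.$$

Let $\mathcal U$ be the set of times $u\ge0$ such that:

(a) $u<T_{5\rho}$ and $u\le T_r+K_1m^{k-2}\rho^2$;

(b) $X[u,T_{\Lambda\rho}]$ avoids $\bar B(\rho)$;

(c) $X[0,u-\varepsilon^2]\cap X[u+\varepsilon^2,T_{\Lambda\rho}]=\varnothing$.

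Say that $X$ is *dense at scale $\rho$* if $|\mathcal U|\ge c_1\varepsilon^\xi\rho^\delta m^{k-\delta}$. This event belongs to $\mathcal G_{\Lambda\rho}$.

LEMMA 10. *The constants can be chosen so that*

$$P\big(A_R,\ X\text{ is dense at scale }\rho,\ X[T_{\Lambda\rho},T_R]\cap\bar B(5\rho)=\varnothing\bigm|\mathcal G_{r/e}\big)\ge ce^{-Cm^k}P(A_R\mid\mathcal G_{r/e}).$$

PROOF. On $\mathrm{Sep}_{\Lambda\rho}$, item 4 of Proposition 1 and Lemma 3 give

$$P\big(A_R,\ X[T_{\Lambda\rho},T_R]\cap\bar B(5\rho)=\varnothing\bigm|\mathcal G_{\Lambda\rho}\big)\ge(c-C\Lambda^{-1/2})(\Lambda\rho/R)^\xi.$$

Fix $\Lambda$ so that the first factor on the right is positive. By item 2,

$$P(A_R\mid\mathcal G_{r/e})\le C(r/R)^\xi P(A_r\mid\mathcal G_{r/e}).$$

By item 3 and Lemma 2, the event $\mathrm{Sep}_\rho\cap\{T_\rho-T_r\le K_0\rho^2\}$ has conditional probability at least $c(r/\rho)^\xi P(A_r\mid\mathcal G_{r/e})$. It therefore suffices to prove that, on this event,

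$$(4.1)\qquad P(\mathrm{Sep}_{\Lambda\rho},\ X\text{ is dense at scale }\rho\mid\mathcal G_\rho)\ge ce^{-Cm^k}.$$

Scale so that $\rho=1$, and take $v$ as the first coordinate axis. Choose a self-avoiding path in $m^{-1}\mathbb Z^d$ with three parts. It first goes straight from $2v$ to $3v$. It then visits, layer after layer, all the lattice points of

$$Q=[3,4]\times[0,1]^{k-1}\times\{0\}^{d-k},$$

ending on the face $z_1=4$. From there it continues in the direction $v$. We require the following.

- $Y$ follows, within distance $s_0/4$, the guide which goes from $y$ to $2y$ and then in the direction $-v$, until it leaves $B(\Lambda)$.
- $X$ follows at unit speed, within distance $(s_0/4)\wedge(\eta/(2m))$, the guide which goes from $x$ to $2x$ and then along a great circle to $2v$. This takes time less than $5$, and $X$ stays in $B(5/2)$.
- $X$ then follows the lattice path until it has left $B(\Lambda)$, spending time $m^{-2}$ on each edge. On each edge it realizes the event of Corollary 6, scaled by $1/m$.

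By (1.2), the first two requirements have probability at least $ce^{-Cm^2}$. The third involves at most $(m+1)^k+\Lambda m$ edges. Each has conditional probability at least $c$, since it starts and ends within $\eta/(2m)$ of the prescribed vertices. The total probability is at least $ce^{-Cm^k}$.

The paths stay in $H^+$ and $H^-$, and they leave $B(\Lambda)$ at points with $z_1\ge\Lambda/2$ and $z_1\le-\Lambda/2$ respectively. So $\mathrm{Sep}_\Lambda$ holds.

Consider an edge of the lattice path in $Q$. Let $u$ be in the middle half of the corresponding time interval, and $\varepsilon$-cut for that interval. We check that $u\in\mathcal U$. Condition (a) holds with $K_1=K_0+14$. After time $u$, and until $T_\Lambda$, the path stays in $\{z_1\ge3-\eta\}$. This gives (b), and shows that it avoids everything traced before the lattice part.

For (c), it remains to consider two times $u_1\le u-\varepsilon^2$ and $u_2\ge u+\varepsilon^2$ of the lattice part. If both belong to the edge of $u$, then $X(u_1)\ne X(u_2)$ by the choice of $u$. Otherwise $u_2-u_1\ge m^{-2}/4$. The corresponding points of the lattice path are then at distance at least $1/(4\sqrt2\,m)>2\eta/m$, and again $X(u_1)\ne X(u_2)$.

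There are at least $m^k$ such edges, and each contributes at least $c\varepsilon^\xi m^{-\delta}$ to $|\mathcal U|$. This proves (4.1), for a suitable $c_1$. $\square$

4.2. *The covering.* Let $L=\log(1/\varepsilon)$. Given $c_2>0$, say that $t$ is *covered* if $\nu_\varepsilon(V_r(t))\ge c_2h(r)$ for some $r\in[\varepsilon^{1/2},\varepsilon^{1/4}]$.

PROPOSITION 11. *There is $c_2>0$ with the following property. For every $a\in(0,1/4)$, all $\varepsilon$ small enough (depending on $a$) and all $t\in[a,1-a]$,*

$$P(t\text{ is $\varepsilon$-cut and not covered})\le C\varepsilon^\xi L^{-9}.$$

PROOF. Let $X(s)=W_{t+s}-W_t$ and $Y(s)=W_{t-s}-W_t$, and take $r_*=2\varepsilon L$ and $R=L^{-2}$. By (1.1), we may assume that $\mathcal R(\varepsilon)$ holds. Then $T_{r_*},S_{r_*}>\varepsilon^2$ and $T_R,S_R<a$. If $t$ is $\varepsilon$-cut, it follows that $A_R$ holds and that $X[T_{r_*},1-t]$ avoids $Y[S_{r_*},S_R]$. Note that $(r_*/R)^\xi\le C\varepsilon^\xi L^4$.

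Let $n=\lfloor L/(200\log L)\rfloor$, and for $0\le j\le n$ set

$$\rho_j=\varepsilon^{1/2}L^{30j},\qquad r_j=\rho_j/L.$$

Thus $\rho_n\le\varepsilon^{1/3}$. Take $m=\lfloor(c_3\log L)^{1/k}\rfloor$, with $c_3$ so small that the factor $ce^{-Cm^k}$ in Lemma 10 is at least $L^{-1/2}$ for large $L$. For $j<n$, let $E_j$ be the event that $X$ is dense at scale $\rho_j$ (with $r=r_j$) and avoids $\bar B(5\rho_j)$ between the times $T_{\Lambda\rho_j}$ and $T_{r_{j+1}/e}$. It belongs to $\mathcal G_{r_{j+1}/e}$. Applying Lemma 10 successively under $P(\cdot\mid A_R)$,

$$P(A_R,\text{ no $E_j$ occurs})\le C\varepsilon^\xi L^4(1-L^{-1/2})^n\le C\varepsilon^\xi L^{-9}.$$

By Lemma 3,

$$\sum_{j<n}P\big(A_R\cap\mathrm{Ret}(5\rho_j,r_{j+1}/e)\big)\le CL\cdot L^{-29/2}\,\varepsilon^\xi L^4\le C\varepsilon^\xi L^{-9}.$$

Outside these events, if $t$ is $\varepsilon$-cut, there is a $j$ such that $X$ is dense at scale $\rho=\rho_j$ and avoids $\bar B(5\rho)$ during $[T_{\Lambda\rho},1-t]$.

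We claim that $t+u$ is then $\varepsilon$-cut for every $u\in\mathcal U$. The path after time $t+u+\varepsilon^2$ avoids:

- $W[0,t-\varepsilon^2]$, because $t$ is $\varepsilon$-cut;
- $W[t-\varepsilon^2,t]$, which lies in $W_t+B(\rho)$, by (b) and the absence of returns;
- $W[t,t+u-\varepsilon^2]$, which lies in $W_t+B(5\rho)$, by (c) and the absence of returns.

On $\mathcal R(\varepsilon)$ we have $T_{r_j}\le9\rho^2$. By (a), in both the spatial and the temporal case, $t+\mathcal U\subset V_{K_2\rho}(t)$ for a constant $K_2$. Hence

$$\nu_\varepsilon(V_{K_2\rho}(t))\ge c_1\rho^\delta m^{k-\delta}\ge c\rho^\delta(\log L)^{1-\delta/k}\ge c_2h(K_2\rho),$$

and $t$ is covered. $\square$

We can now bound $\mathcal H(\mathcal C)$. Consider the multiples $t_i$ of $\varepsilon^2$ in $[a,1-a]$. Every point of $\mathcal C\cap[2a,1-2a]$ is within $\varepsilon^2/2$ of some $t_i$, which is then $\varepsilon$-cut. On $\mathcal R(\varepsilon)$, the $D$-distance between the two is at most $\varepsilon L$.

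For each covered $t_i$, choose a ball $V_r(t_i)$ as in the definition. By Vitali's lemma, there is a disjoint subfamily whose triples cover all these balls. The contribution of the triples to the Hausdorff sum is at most $6^\delta c_2^{-1}M_\varepsilon$.

Around each $t_i$ which is $\varepsilon$-cut and not covered, use the closed ball of radius $\varepsilon L$. By Proposition 11, the expected contribution of these balls is at most

$$C\varepsilon^{-2}\varepsilon^\xi L^{-9}h(2\varepsilon L),$$

which tends to $0$ because $\xi+\delta=2$.

Along $\varepsilon=2^{-n}$, the event $\mathcal R(\varepsilon)$ almost surely holds eventually. By Fatou's lemma,

$$E\,\mathcal H(\mathcal C\cap[2a,1-2a])\le6^\delta c_2^{-1}\sup_\varepsilon EM_\varepsilon\le C.$$

The bound does not depend on $a$, so $E\,\mathcal H(\mathcal C)<\infty$.

**5. Positivity.** We construct a Frostman measure from $\nu_\varepsilon$, after discarding the times around which there is too much mass.

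5.1. *The truncation.* Given $K$, say that $t\in[1/4,3/4]$ is *$r$-heavy* if $\nu_\varepsilon(V_r(t))>Kh(r)$.

PROPOSITION 12. *There is a constant $K$ such that, for all small $r$ and all $\varepsilon\le r^2$,*

$$E\,\nu_\varepsilon\{t:t\text{ is $r$-heavy}\}\le C(\log(1/r))^{-2}.$$

PROOF. In this proof, $L=\log(1/r)$. By Lemma 5 and (1.1), we may restrict the expectation to $\mathcal R(r)$. Fix $t_0\in[1/4,3/4]$ and let

$$I=[t_0-r^2,t_0+r^2],\qquad I^+=[t_0-2r^2,t_0+2r^2],\qquad Z=M_\varepsilon(I^+).$$

Then $\nu_\varepsilon(I)\le Z$ and $EZ^2\le Cr^{2\delta}$. It suffices to show that the heavy times in $I$ contribute at most $Cr^2L^{-2}$.

*Late returns.* Place the origin of space at $W_{t_0}$. Let $X$ be the path after $I^+$, and $Y$ the time-reversed path before $I^+$. Given the increments in $I^+$, these are independent Brownian motions. Set

$$r_*=3rL,\qquad r_1=rL^{30},\qquad R=L^{-2}.$$

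On $\mathcal R(r)$, both start in $B(r_*)$, and both leave $B(R)$ while still within the time range $[0,1]$. If $\nu_\varepsilon(I)>0$, they are disjoint within that range.

Say that there is a *late return* if, within that range, one of them visits $\bar B(r_*)$ after leaving $B(r_1)$. In this case $A_R\cap\mathrm{Ret}(r_*,r_1)$ holds, possibly with the roles of $X$ and $Y$ exchanged. By Lemma 3, late returns contribute at most

$$C\,E[Z]\,(r_*/r_1)^{1/2}(r_*/R)^\xi\le Cr^\delta L^{-29/2}r^\xi L^4\le Cr^2L^{-2}.$$

*The local event.* Let $s=r^2L^{64}$, $J=[t_0-2s,t_0+2s]$ and $m=\lceil(200\log L)^{1/k}\rceil$. We define an event $\mathcal B$, depending only on the increments in $J$, such that

$$(5.1)\qquad P(\mathcal B)\le CL^{-101},$$

and which holds whenever $\mathcal R(r)$ holds, there is no late return and $I$ contains a heavy time.

In the temporal case, take $\mathcal B=\{Z>Kh(r)\}$. Since $V_r(t)\subset I^+$ for $t\in I$, it has the required property. For $K$ large, (5.1) follows from item 1 of Lemma 7.

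In the spatial case, consider the balls of radius $2r$ centered at those points of $W_{t_0-2s}+r\mathbb Z^d$ which are within distance $3rL^{33}$ of $W_{t_0-2s}$. There are at most $CL^{99}$ of them. Let $\mathcal B$ be the event that, for one of these balls, the times which are $(2r/m)$-regular for $J$ and at which $W$ is in the ball have $\nu_\varepsilon^J$-mass larger than $Kh(r)$. For $K$ large, Proposition 9 gives $P(\mathcal B)\le CL^{99}e^{-m^d}$, which implies (5.1).

Suppose now that $\mathcal R(r)$ holds, that there is no late return and that $t\in I$ is heavy. We have $B(W_t,r)\subset B(r_*)$, and both $X$ and $Y$ leave $B(r_1)$ within time $9r^2L^{62}$. Hence $V_r(t)\subset[t_0-s,t_0+s]$. On $\mathcal R(r)$, all the times in this interval are $(2r/m)$-regular for $J$, and $\operatorname{diam}W(J)\le2rL^{33}$. So $B(W_t,r)$ is contained in one of our balls. Since $\nu_\varepsilon\le\nu_\varepsilon^J$ on $J$, the event $\mathcal B$ holds.

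*Conclusion.* If $\nu_\varepsilon(I)>0$, the parts of $W[0,1]$ before and after $J$ are disjoint. Given the increments in $J$, and when $\operatorname{diam}W(J)\le2rL^{33}$, this has probability at most $Cr^\xi L^{42}$ by (2.3). The remaining contribution is therefore at most

$$Cr^\xi L^{42}E[Z;\mathcal B]\le Cr^2L^{42-101/2}\le Cr^2L^{-2}.\qquad\square$$

COROLLARY 13. *For $W_0=0$, we have $P(\mathcal T,\ \mathcal H(\mathcal C\cap[1/4,3/4])>0)>0$.*

PROOF. Let $\tilde\nu_\varepsilon$ be the restriction of $\nu_\varepsilon$ to the times in $[1/4,3/4]$ which are not $e^{-n}$-heavy for any $n\ge n_0$ with $e^{-2n}\ge\varepsilon$. By Propositions 4 and 12, we can fix $n_0$ so that $E[\tilde\nu_\varepsilon([0,1]);\mathcal T]\ge c$ for all small $\varepsilon$. By Lemma 5 and the Paley–Zygmund inequality, the event $\mathcal T\cap\{\tilde\nu_\varepsilon([0,1])\ge c\}$ has probability at least $c$, for a smaller $c$. With positive probability it occurs for infinitely many $\varepsilon\in\{2^{-j}:j\geq1\}$.

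Let $r=e^{-n}$ with $n\ge n_0$, and let $\varepsilon\le r^2$. If a ball $V_{r/2}(t)$ has positive $\tilde\nu_\varepsilon$-mass, it contains a time $u$ which is not $r$-heavy, and it is contained in $V_r(u)$. Therefore

$$\tilde\nu_\varepsilon(V_{r/2}(t))\le Kh(r)\qquad\text{for all }t.$$

In particular, the total masses are bounded. On the event above, we can extract a nonzero weak limit $\tilde\nu$. It is supported on $\mathcal C\cap[1/4,3/4]$, and it satisfies the same bounds because the balls are open. The mass distribution principle concludes. $\square$

5.2. *The zero–one law.* As in [7], we pass to probability one by using the scales near the starting point. For $j\ge1$, let $\rho=10^{-j}$, let $\sigma_j$ be the exit time of $W$ from $B(\rho)$, and let $v_0=W_{\sigma_j}/\rho$. Let $\sigma_0$ be the exit time from $B(1)$. Call $G_j$ the event that:

- the path $\rho^{-1}(W_{\sigma_j+\rho^2t}-W_{\sigma_j})$, $t\in[0,1]$, realizes the event of Corollary 13 in the direction $v_0$;
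- $W$ avoids $\bar B(1.8\rho)$ between the times $\sigma_j+\rho^2$ and $\sigma_0$.

Under the first condition, $|W|\le1.8\rho$ up to time $\sigma_j+3\rho^2/4$, and $|W|\ge1.2\rho$ during $[\sigma_j+\rho^2/4,\sigma_j+\rho^2]$. On $G_j$, the cut times given by Corollary 13 are thus cut times for the whole of $W[0,\sigma_0]$.

Set $g(j)=1/j$ if $d=2$ and $g(j)=1$ if $d=3$. At time $\sigma_j+\rho^2$, the first condition places $|W|$ in $[1.975\rho,2.025\rho]$. The strong Markov property and the exit probabilities of annuli give

$$cg(j)\le P(G_j)\le Cg(j),\qquad P(G_i\cap G_j)\le Cg(i-j)g(j)\quad\text{for }i>j.$$

By the Kochen–Stone lemma, infinitely many $G_j$ occur with positive probability.

Almost surely, $W$ stays away from $0$ on every compact subinterval of $(0,\infty)$. Up to a null set, the event that infinitely many $G_j$ occur is therefore unchanged if $\sigma_0$ is replaced by any $\sigma_n$, or by $1$. By Blumenthal's law it has probability one. The version with time $1$ shows that $\mathcal H(\mathcal C)>0$ almost surely. Together with Section 4, this proves the theorem. $\square$

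**6. The cut point measure.** The theorem provides a nonzero finite measure on the cut points which is defined from the set $W(\mathcal C)$ alone. Since $h(ar)/h(r)\to a^\delta$ as $r\to0$, it scales with exponent $\delta$, as does the Minkowski content of [6]. We expect the two measures to be deterministic multiples of each other, as Zhan [13] proved for SLE. We have not proved this.
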